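\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Shape and stability of fractional neckpinches]{The shape and the stability of neckpinches\\ in fractional mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the singularity which forms when two almost parallel sheets of a hypersurface moving by fractional mean curvature of order $s$ come into contact. For every dimension $n\ge2$ and every $s\in(0,1)$, and with no symmetry assumption, the $(1+s)$-th power of the width of the neck remains of class $C^{2,\alpha}$ up to the singular time. This determines the blow-up rate, the tangent flow, the profile of the neck and the way in which it opens afterwards. Nondegenerate neckpinches are stable under all small perturbations of the initial set. In particular, there is an open set of Jordan curves which pinch at exactly one point, with a cusp of exponent $2/(1+s)$. We also construct neckpinches of every even order. Those of order at least four form while the classical curvatures stay bounded.
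\end{abstract}
\maketitle

\section{Introduction}

We study how a set $E_t\subset\R^n$, $n\ge2$, becomes singular when it moves by the \emph{fractional mean curvature flow}
\begin{equation}\label{flow}
\partial_tX\cdot\nu=-H^s_{E_t}(X),\qquad X\in\partial E_t.
\end{equation}
Here $\nu$ is the outer normal, $s\in(0,1)$ is fixed, and
\[
H^s_E(X):={\rm p.v.}\int_{\R^n}\frac{\chi_{\R^n\setminus E}(Y)-\chi_E(Y)}{|X-Y|^{n+s}}\,dY.
\]
Equation \eqref{flow} is the gradient flow of the fractional perimeter of \cite{CRS}. It has global viscosity solutions \cite{Im,CMP}, and smooth solutions for a short time \cite{JL}.

Under the classical mean curvature flow, a closed embedded plane curve stays smooth until it disappears \cite{Gr87}, while a dumbbell in $\R^n$, $n\ge3$, can pinch at its neck \cite{Gr89}. Classical neckpinches are well understood. Their rates and profiles were found in \cite{AV,GKS}, and the stability and genericity of the nondegenerate ones are studied in \cite{CDS,Sz}.

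Cinti, Sinestrari and Valdinoci \cite{CSV} discovered that under \eqref{flow} a neck can close in every dimension, including the plane, because the two sides of a thin strip attract each other. Their proof confines the set by a barrier, so it does not describe the singularity. It leaves open at which points and at what rate the neck closes, what it looks like at that moment, and whether this picture survives a perturbation. The usual tool for such questions is Huisken's monotonicity formula \cite{Hu}, and no fractional analogue of it is available, see \cite{CN1}. As far as we know, the singularities analysed so far are those of self-similar solutions \cite{CN1,CN2} and of perturbed spheres \cite{CN2}.

We answer these questions for necks of small slope, which is the kind of neck underlying the barrier of \cite{CSV}. Write $X=(x,z)\in\R^{n-1}\times\R$, let $B_r(x)$ denote a ball of $\R^{n-1}$, and put $\Cy_R:=B_R\times(-R,R)$. We call $E$ a \emph{$\theta$-neck in $\Cy_R$} if either $E$ or $\R^n\setminus\overline E$ coincides in $\Cy_R$ with
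\[
\{-b(x)<z<a(x)\},\qquad\text{where}\quad a+b>0,\quad |a|,|b|<R/2,\quad|\nabla a|,|\nabla b|\le\theta.
\]
The width of the neck, its mid-surface and our main unknown are
\[
W:=a+b,\qquad m:=\frac{a-b}2,\qquad v:=W^{1+s}.
\]
We also set
\[
\omega:=\int_{\R^{n-1}}\frac{dh}{(1+|h|^2)^{(n+s)/2}},\qquad\mu:=\frac{2\omega}s,\qquad c_*:=2(1+s)\mu.
\]
A slab of width $W$ has fractional curvature $\mu W^{-s}$, so it shrinks according to $v'=-c_*$.

\begin{thm}\label{thm-profile}
There exist $\theta_0,\alpha>0$, depending only on $n$ and $s$, with the following property. Let $E_t$, $t<T$, be a smooth solution of \eqref{flow} which is a $\theta_0$-neck in $\Cy_R$ for all $t$ close to $T$, and suppose that $a(0,t),b(0,t)\to0$ as $t\to T$.

Then, near $x=0$, the functions $v$, $\nabla v$, $D^2v$, $m$, $\nabla m$ extend continuously to $t=T$, and $v(\cdot,t)$ is bounded in $C^{2,\alpha}$ uniformly in $t\le T$. After a rotation which makes $\nabla m(0,T)=0$, there is a quadratic form $Q\ge0$ such that, as $(x,t)\to(0,T)$:
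\begin{itemize}
\item[(i)] the width satisfies
\begin{equation}\label{profile}
W(x,t)^{1+s}=c_*(T-t)+Q(x)+o\big(T-t+|x|^2\big),
\end{equation}
and the rescaled necks converge to the horizontal shrinking slab;
\item[(ii)] $|H^s_{E_t}|=(\mu+o(1))W^{-s}$ and the classical principal curvatures are $O(W^{-s})$, so both are $O\big((T-t)^{-s/(1+s)}\big)$.
\end{itemize}
Near the origin, the singular set at time $T$ lies in a $C^1$ submanifold of dimension $\dim\ker Q$.
\end{thm}

If the hypotheses of Theorem \ref{thm-profile} hold after a rigid motion, we say that the flow has a \emph{flat neckpinch}. This includes every singularity at which exactly two sheets meet while converging in $C^1$. We call the neckpinch \emph{nondegenerate} if $Q$ is positive definite. The singular point is then isolated, and the final width is asymptotic to $Q(x)^{1/(1+s)}$.

Formula \eqref{profile} also describes the weak evolution after the singular time.

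\begin{thm}\label{thm-after}
In the setting of Theorem \ref{thm-profile}, with $\nabla m(0,T)=0$, let $u$ be the level set solution which is initially positive in the phase forming the neck and negative in the other. Put
\begin{align*}
\Psi&:=Q(x)-c_*(t-T)-|2(z-m(x,T))|^{1+s},\\
\varrho&:=|x|^2+|t-T|+|z-m(x,T)|^{1+s}.
\end{align*}
For every $\eta>0$ there is a space-time neighbourhood of $(0,T)$ in which $u>0$ where $\Psi>\eta\varrho$, and $u<0$ where $\Psi<-\eta\varrho$.
\end{thm}

Thus a nondegenerate neck breaks at once, and the opening is asymptotic to the ellipsoid $\{Q(x)<c_*(t-T)\}$. In the plane the neck is cut in two, and in higher dimension a hole appears. Next we show that this behaviour is stable.

\begin{thm}\label{thm-stable}
Consider the smooth bounded sets whose evolution has, at its first singular time, exactly one singular point, and this point is a nondegenerate flat neckpinch. These sets form a nonempty open class in the $C^\infty$ topology. On this class the singular time and the singular point are continuous functions of the initial set.
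\end{thm}

Finally, there are neckpinches of every even order.

\begin{thm}\label{thm-orders}
For every even integer $p\ge2$ there is a smooth embedded sphere in $\R^n$ whose evolution has, at its first singular time $T$, a flat neckpinch at the origin and no other singular point, and satisfies for some $\kappa>0$
\[
W(x,t)^{1+s}=c_*(T-t)+\kappa|x|^p+o\big(T-t+|x|^p\big).
\]
If $p\ge4$, the second fundamental form and its derivatives of order at most $\frac p{1+s}-2$ remain bounded on the whole hypersurface up to time $T$.
\end{thm}

These results differ from the classical ones in two ways. First, a classical nondegenerate neckpinch has a universal profile with a logarithmic correction. Here there is no logarithm, and $Q$ depends on the solution. The reason is that the quadratic term acts on the length $(T-t)^{1/2}$, which is much larger than the diffusion length $(T-t)^{1/(1+s)}$. Second, in the classical flow the curvature must blow up at least at the scale invariant rate. Here it stays below that rate, which would be $(T-t)^{-1/(1+s)}$, and it need not blow up at all.

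The main step in the proofs is Proposition \ref{KEY}. Consider a neck whose width varies on a length $\ell\gg W$. The proposition shows that $\partial_tv$ is constant in space, together with its derivatives, up to errors of relative size $(W/\ell)^s$. These errors are integrable in time. The estimate loses two derivatives, and we recover them by a maximum principle for one derivative of high order, using the damping produced by the shrinking of $\ell$.

Some of our tools come from elsewhere. High order weighted estimates which treat a nonlocal term as a perturbation of a self-similar blow-up were used for the Burgers equation in \cite{OP}. The lower bound for the dissipation in Lemma \ref{SMOOTH} is the nonlinear maximum principle of Constantin and Vicol \cite{CV}. We control $\nabla v$ by Glaeser's inequality \cite{Gl}. The topological argument in the proof of Theorem \ref{thm-orders} follows \cite{BK,MZ}.

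We do not classify all singularities of \eqref{flow}. In particular, we do not treat necks modelled on a round tube in dimension $n\ge3$. Theorem \ref{thm-after} describes the continuation to leading order only, and does not assert that it is smooth.

The rest of the paper has four sections:
\begin{itemize}
\item Section 2 collects the facts we need on smooth and viscosity solutions;
\item Section 3 contains the estimates for thin necks;
\item Section 4 proves Theorems \ref{thm-profile} and \ref{thm-after};
\item Section 5 proves Theorems \ref{thm-stable} and \ref{thm-orders}.
\end{itemize}

\section{Smooth solutions, viscosity solutions and comparison principles}

Smooth solutions are always bounded sets. Equation \eqref{flow} is invariant under taking complements, so in local arguments we may assume that the neck is $E_t$ itself. It is also invariant under the scaling $(X,t)\mapsto(rX,r^{1+s}t)$. All constants may depend on $n$ and $s$. Norms of tensors are Euclidean, and $\la q\ra:=\sqrt{1+|q|^2}$.

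A family of sets is \emph{bounded in $C^k$ on $O\subset\R^n$} if there is $\rho>0$ with the following property: in the ball of radius $\rho$ around any of its boundary points in $O$, each set is the subgraph, over the tangent plane, of a function with $C^k$ norm at most $1/\rho$. A point is \emph{regular} at time $T$ if $\{E_t\}_{t<T}$ is bounded in $C^3$ on a neighbourhood of it. Otherwise it is \emph{singular}.

\begin{prop}[\cite{JL}]\label{short}
Let $E$ be bounded with $C^{1,1}$ boundary. There is $\tau>0$ such that every set sufficiently close to $E$ in $C^2$ has a unique classical evolution on $(0,\tau]$. It is smooth for $t>0$. The $C^k$ norm of its height function over a fixed smooth hypersurface is bounded by $C_kt^{-N_k}$, with constants independent of the initial set.
\end{prop}

In particular, a solution which is bounded in $C^3$ on all of $\R^n$ up to time $T$ continues past $T$.

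In the level set approach, every level set of a function $u(\cdot,t)$ moves by \eqref{flow} in the viscosity sense. We use the following results of \cite{Im}, see also \cite{CMP}. For each bounded Lipschitz datum there is a unique bounded solution, and solutions satisfy the comparison principle. Locally uniform limits of uniformly bounded solutions are solutions. The sets $\{u>0\}$ and $\{u<0\}$ depend only on the corresponding initial sets.

Both level set solutions and smooth solutions can be compared with smooth barriers \cite{CMP,SV}. Comparison with shrinking balls gives the following.

\begin{lem}\label{balls}
There is $C>0$ such that, if $t'<t$ and the ball of radius $C(t-t')^{1/(1+s)}$ around $X$ lies in one phase at time $t'$, then $X$ lies in the same phase at time $t$.
\end{lem}

Now let $D_t$ be a smooth family of bounded sets whose normal velocity differs from $-H^s_{D_t}$ by at most $e(t)$. A normal displacement of size $d$ changes the fractional curvature by $O(d)$. Hence the parallel sets at distance $\pm e^{Ct}(d_0+\int_0^te)$ are barriers, as long as this distance is small. We record three consequences.
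\begin{itemize}
\item[(S1)] While the smooth solution exists, it coincides with the level set evolution. To see this, take $e=0$ and let $d_0\to0$.
\item[(S2)] A solution with smooth initial set is smooth up to $t=0$. Indeed, the formal Taylor polynomial of the solution in $t$, of degree $L$, has $e=O(t^L)$, so it is within $O(t^{L+1})$ of the solution. We interpolate this with the bounds of Proposition \ref{short}, for $L$ large.
\item[(S3)] On compact subintervals of the interval of existence, solutions depend continuously on the initial set in $C^\infty$. The barriers give continuity in $C^0$, and the same interpolation gives the rest.
\end{itemize}

\section{The nonlocal curvature of thin necks}

Fix an integer $p\ge2$ and put $k:=p+2$. Given a positive smooth function $\phi(x)$, independent of time, we associate to an evolving neck a horizontal length and an aspect ratio:
\[
\ell:=\phi\,v^{1/p},\qquad\sigma:=\frac W\ell=\phi^{-1}v^{\frac1{1+s}-\frac1p}.
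\]
The exponent of $v$ in $\sigma$ is positive. For constants $A,N\ge1$ we consider the low order bounds
\begin{equation}\label{L}\tag{L}
|D^jv|\le\frac{Av}{\ell^j},\quad|D^j\phi|\le\frac{A\phi}{\ell^j}\quad(j=1,2),\qquad|D^2m|\le\frac{AW}{\ell^2},
\end{equation}
and the top order bound
\begin{equation}\label{U}\tag{U}
|D^ka|,\ |D^kb|\le\Theta:=\frac{NW}{\ell^k}.
\end{equation}

\begin{prop}\label{KEY}
There is $\bar\theta=\bar\theta(p)\in(0,\frac12)$ with the following property. For every $A$ there is $N_0$, and for every $N\ge N_0$ there are $\epsilon,C>0$, such that the following holds.

Let $E_t$ be a smooth solution which at time $t$ is a $\bar\theta$-neck in $\Cy_R$. Let $x$ be a point with $\sigma(x,t)\le\epsilon$, and put $r:=\ell(x,t)/(4A)$. Assume that $r\le R/4$, that $B_r(x)\subset B_R$, and that \eqref{L} and \eqref{U} hold on $B_r(x)$ at time $t$. Then, at $(x,t)$:
\begin{itemize}
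\item[(i)] $|D^ja|+|D^jb|\le CW\ell^{-j}$ for $2\le j\le k$;
\item[(ii)] $-2c_*\le\partial_tv\le-c_*/2$, and
\begin{align*}
\big|\partial_tv+c_*\la\nabla m\ra^{1+s}\big|&\le C\sigma^s,\\
|D^j\partial_tv|&\le C\sigma^s\ell^{-j}\qquad(1\le j\le p),\\
|D^j\partial_tm|&\le C\ell^{-s-j}\qquad\ (0\le j\le p);
\end{align*}
\item[(iii)] if $f\in\{a,b\}$ and $|D^kf|=\Theta$, then $\partial_t(|D^kf|-\Theta)<0$.
\end{itemize}
\end{prop}

We first split the curvature and isolate the top order computation. Let $K(Z):=|Z|^{-n-s}$. Let $K_1$ be the product of $K$ with a smooth radial cutoff, with values in $[0,1]$, equal to $1$ for $|Z|\le\frac12$ and compactly supported in $\{|Z|<1\}$. For any set $E$, all the derivatives of
\[
F:=(K-K_1)*(\chi_{\R^n\setminus E}-\chi_E)
\]
are bounded independently of $E$. Define
\[
G(h,z):=\int_0^zK_1(h,\tau)\,d\tau,\qquad S(h,z):=\int_z^\infty K_1(h,\tau)\,d\tau,
\]
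and write $\Delta_hg:=g(x)-g(x+h)$. Suppose that $E$ agrees with $\{-b<z<a\}$ in the unit ball around $(x,a(x))$. Integrating first in the vertical variable, we find
\begin{equation}\label{split}
H^s_E(x,a(x))=I[a](x)+J(x)+F(x,a(x)),
\end{equation}
where
\[
I[a](x):=2\,{\rm p.v.}\!\int G(h,\Delta_ha)\,dh,\qquad J(x):=2\int S\big(h,a(x)+b(x+h)\big)\,dh.
\]
If $E$ agrees in that ball with $\{z<a\}$, the same formula holds without $J$. In both cases \eqref{flow} reads $\partial_ta=-\la\nabla a\ra H^s_E$.

By the chain rule, a derivative $\partial^\beta I[f]$ is a sum of terms
\[
I_j(g_1,\dots,g_j):=2\,{\rm p.v.}\!\int\partial_z^jG(h,\Delta_hf)\,\Delta_hg_1\cdots\Delta_hg_j\,dh,
\]
with $g_i=\partial^{\beta_i}f$, $\beta_i\ne0$ and $\sum\beta_i=\beta$. We have $|\partial_z^jG|\le C|h|^{1-n-s-j}$ and $G(-h,-z)=-G(h,z)$. So if all the differences are replaced by their linear parts, the integrand becomes odd in $h$. Subtracting this odd function, we obtain
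\begin{equation}\label{multi}
|I_j(g_1,\dots,g_j)|\le C\|D^2f\|\prod_i\|\nabla g_i\|+C\sum_i[g_i]\prod_{l\ne i}\|\nabla g_l\|.
\end{equation}
Here $\|\cdot\|$ is the supremum on $B_1(x)$, and
\[
[g]:=\int_{B_1}|\nabla g(x+h)-\nabla g(x)|\,|h|^{1-n-s}\,dh\le C\|D^2g\|.
\]
To get \eqref{multi} we wrote $\Delta_hg+\nabla g(x)\cdot h=\int_0^1(\nabla g(x)-\nabla g(x+\tau h))\cdot h\,d\tau$ and changed variables. The case $j=0$ gives $|I[f]|\le C\|D^2f\|$. In particular, the derivatives of $I[f]$ up to order $k-2$ are controlled by those of $f$ up to order $k$.

\begin{lem}\label{TOP}
Let $k\ge4$ and $\Lambda\ge1$. Suppose that, at a given time, $|\nabla f|\le1$ on $B_1(x)$ and
\[
\partial_tf=-\la\nabla f\ra\,(I[f]+\Phi)\quad\text{near }x,
\]
with $f$ and $\Phi$ smooth. Let $U:=D^kf$, and let $\Theta$ be a function such that $|U|\le\Theta$ on $B_1(x)$,
\[
|U(x)|=\Theta(x)=:\lambda\in(0,1]\qquad\text{and}\qquad\|\Theta\|_{C^2(B_1(x))}+\sum_{j=2}^k\|D^jf\|\le\Lambda\lambda.
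\]
Put $\Gamma:=\int_{B_{1/4}}|\Delta_hU|^2|h|^{-n-s}dh$. Then, at $x$,
\[
\partial_t|U|\le-\frac{c\,\Gamma}\lambda-\la\nabla f\ra\frac U\lambda\cdot D^k\Phi+C\lambda\Big(1+\sum_{j<k}|D^j\Phi|\Big),
\]
where $c,C>0$ depend on $k$ and $\Lambda$.
\end{lem}

\begin{proof}
If $g$ is a derivative of $f$ of order $k-1$, then $[g]\le C(\lambda+\Gamma^{1/2})$. This follows from the Cauchy--Schwarz inequality, because $|h|^{2-n-s}$ is integrable on $B_1\subset\R^{n-1}$. By \eqref{multi}, the derivatives of $I[f]$ of order at most $k-1$ are $O(\lambda+\Gamma^{1/2})$, and so is $D^kI[f]-I_1(U)$.

The derivatives of $\la\nabla f\ra$ of order between $1$ and $k$ are $O(\lambda)$, apart from the term $\la\nabla f\ra^{-1}\nabla f\cdot\nabla U$. Therefore
\begin{align*}
\partial_tU={}&-\la\nabla f\ra\big(I_1(U)+D^k\Phi\big)-(I[f]+\Phi)\frac{\nabla f\cdot\nabla U}{\la\nabla f\ra}\\
&+O\Big(\lambda+\Gamma^{1/2}+\lambda\sum_{j<k}|D^j\Phi|\Big).
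\end{align*}
We multiply by $U(x)/\lambda$. Since $|U|$ touches $\Theta$ from below, $\nabla|U|=\nabla\Theta=O(\lambda)$ at $x$, which takes care of the transport term. Moreover
\[
2U(x)\cdot\Delta_hU=\Delta_h|U|^2+|\Delta_hU|^2\ge\Delta_h\Theta^2+|\Delta_hU|^2.
\]
The kernel $K_1(h,\Delta_hf)$ of $I_1$ is nonnegative, and it is at least $c|h|^{-n-s}$ on $B_{1/4}$. Hence, by \eqref{multi},
\[
U(x)\cdot I_1(U)\ge\tfrac12I_1(\Theta^2)+2c\,\Gamma\ge2c\,\Gamma-C\lambda^2.
\]
We conclude by using $C\Gamma^{1/2}\le c\,\Gamma/\lambda+C'\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{KEY}]
Constants $C_0$ depend only on $p$. Constants $C_A$ may also depend on $A$, and constants $C$ also on $N$. We rescale so that $r=1$, and we put $w:=W(x,t)=4A\sigma(x,t)$. The roles of $a$ and $b$ are symmetric.

\smallskip
\emph{Step 1: bounds on $B_1(x)$.} By \eqref{L} we have $|\nabla\ell|\le\frac32A$. So on $B_1(x)$ the function $\ell$ is comparable to $4A$, and then $W$ is comparable to $w$. Thus $\nabla W$, $D^2a$ and $D^2b$ are bounded by $C_Aw$. Interpolating with \eqref{U},
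\begin{equation}\label{interp}
\|D^ja\|+\|D^jb\|\le C_AN^{\frac{j-2}{k-2}}\,w\qquad(2\le j\le k).
\end{equation}
This proves (i). We take $\epsilon$ so small that these bounds are less than $1$. Then $F(\cdot,a)$ is bounded in $C^k$, and the derivatives of $I[a]$ at $x$ are bounded up to order $p$.

\smallskip
\emph{Step 2: the attraction of the opposite sheet.} Let $Z:=a(x)+b(x+h)$, for $|h|<1$. Since $|Z-w|\le\bar\theta|h|$, we have
\begin{equation}\label{cone}
|h|^2+Z^2\ge(1-\bar\theta)(|h|^2+w^2).
\end{equation}
Hence $|\partial_z^jS(h,Z)|\le C_0(|h|+w)^{1-n-s-j}$ for $0\le j\le k$, and the integral of this bound is at most $C_0w^{-s-j}$.

The first derivatives of $Z$ with respect to $x$ are bounded by $|\nabla W|+\|D^2b\|\le C_Aw$. The higher ones satisfy \eqref{interp}. If $k$ is a sum of two or more positive integers $j_i$, then $\sum(j_i-2)_+\le k-3$. The chain rule now gives $|D^jJ|\le Cw^{-s}$ for $j\le k$, and
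\begin{equation}\label{DkJ}
\Big|D^kJ+2\int K_1(h,Z)\big(D^ka(x)+D^kb(x+h)\big)\,dh\Big|\le C_AN^{\frac{k-3}{k-2}}w^{-s}.
\end{equation}

\smallskip
\emph{Step 3: proof of} (ii). In this step, $O_p(\delta)$ denotes a function whose derivatives at $x$ of order $0,\dots,p$ are bounded by $C\delta$. Write $Z=W+q\cdot h+\mathcal R$, with $q:=\nabla b$. Since $k=p+2$, we have $\mathcal R=O_p(w|h|^2)$. Then
\[
J=2\int_{\{z>W+q\cdot h\}}K_1\,dh\,dz-2\int\!\!\int_0^1K_1(h,W+q\cdot h+\tau\mathcal R)\,\mathcal R\,d\tau\,dh.
\]
In the last integral, the second argument of $K_1$ satisfies \eqref{cone}, and its derivatives in $x$ are $O(w)$. So this term is $O_p(w)$, because $(|h|+w)^{-n-s}|h|^2$ has bounded integral on $B_1$.

The first integral is taken over a half-space at distance $W/\la q\ra$ from the origin. With $K$ in place of $K_1$, the first term equals $\mu\la q\ra^sW^{-s}$. The contribution of $K-K_1$ is a smooth function of this distance, with bounded derivatives. Hence \eqref{split} gives
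\[
\partial_ta=-\mu\la\nabla a\ra\la\nabla b\ra^sW^{-s}+O_p(1).
\]
Both $\nabla a-\nabla m$ and $\nabla b+\nabla m$ equal $\nabla W/2=O_p(w)$. Therefore
\[
\partial_ta=-\mu\la\nabla m\ra^{1+s}W^{-s}+O_p(1),
\]
and the same formula holds for $\partial_tb$. Subtracting and adding,
\[
\partial_tm=O_p(1),\qquad\partial_tv=-c_*\la\nabla m\ra^{1+s}+O_p(w^s).
\]
The derivatives of $\la\nabla m\ra^{1+s}$ of order $1,\dots,p$ are $O(w)$. Scaling back, we obtain (ii) for $\epsilon$ small.

\smallskip
\emph{Step 4: proof of} (iii). Let $f=a$ and $\lambda:=\Theta(x,t)=(4A)^{-k}Nw$. By \eqref{L} and \eqref{interp}, Lemma \ref{TOP} applies with $\Lambda=C_A$ and $\Phi=J+F(\cdot,a)$. By \eqref{cone},
\[
\int K_1(h,Z)\,dh\le(1+C_0\bar\theta)\,\omega\,w^{-1-s},\qquad\int K_1(h,Z)|h|\,dh\le C_0w^{-s}.
\]
We use these bounds in \eqref{DkJ}, together with $|D^kb(x+h)|\le\lambda(1+C_A|h|)$ and $4\omega=2s\mu$. Lemma \ref{TOP} then gives
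\[
\partial_t|D^ka|\le\lambda w^{-1-s}\Big(2s\mu+C_0\bar\theta+C_AN^{-\frac1{k-2}}+Cw^s\Big).
\]
On the other hand, $\Theta=N\phi^{-k}W^{-s-2(1+s)/p}$, and $-\partial_tW\ge2\mu w^{-s}-C$ by Step 3. So
\[
\partial_t\Theta\ge\lambda w^{-1-s}\Big(2s\mu+\frac{4(1+s)\mu}p-Cw^s\Big).
\]
We obtain (iii) by choosing first $\bar\theta$ small, then $N_0$ large, and finally $\epsilon$ small.
\end{proof}

\begin{cor}\label{ODE}
Suppose that the hypotheses of Proposition \ref{KEY} hold at $x$ for all times in $[t',t]$, with $\epsilon$ reduced if necessary. Then $v$, $\ell$ and $\sigma$ decrease at $x$ on this interval, and
\begin{align*}
|D^pv(x,t)-D^pv(x,t')|&\le C\phi(x)^{-p}\sigma(x,t')^s,\\
|\nabla m(x,t)-\nabla m(x,t')|&\le C\sigma(x,t')^{1+s}.
\end{align*}
If $p=2$ and $A'\ge\frac12$, the inequality $|D^2m|\le A'W\ell^{-2}$ at $x$ is preserved on $[t',t]$.
\end{cor}

\begin{proof}
At a fixed $x$, the ratio $\sigma$ is a multiple of a positive power of $v$, and $\partial_tv\le-c_*/2$. Hence $\int_{t'}^t\sigma^\beta v^{-1}\le C_\beta\,\sigma(x,t')^\beta$ for all $\beta>0$. The two estimates follow from (ii), since $\ell^{-p}=\phi^{-p}/v$ and $\ell^{-1-s}=\sigma^{1+s}/v$.

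If $p=2$, then $W\ell^{-2}=\phi^{-2}W^{-s}$ increases at a rate of at least $cW^{-s}\ell^{-2}$, while $|\partial_tD^2m|\le C\sigma^sW^{-s}\ell^{-2}$.
\end{proof}

Lemma \ref{TOP} also yields an interior estimate for a single sheet, with no assumption on the rest of the set.

\begin{lem}\label{SMOOTH}
For each $k\ge4$ there are $\theta_k\in(0,1)$ and $C_k>0$ with the following property. Let $E_t$, $t\in[0,\tau]$, be a smooth solution which agrees with $\{z<f(x,t)\}$ in the region $\{|x|<\rho,\ |z-f(x,t)|<\rho\}$, where $|\nabla f|\le\theta_k$. Assume that either $\tau\ge\rho^{1+s}$, or $|D^kf(\cdot,0)|\le\rho^{1-k}$ on $B_\rho$. Then $|D^kf(\cdot,\tau)|\le C_k\rho^{1-k}$ on $B_{\rho/2}$.
\end{lem}

\begin{proof}
Let $\rho=1$. In the first case we may assume $\tau=1$, and we put
\[
\Theta:=M\Big((1-|x|^2)^{1-k}+t^{\frac{1-k}{1+s}}\Big).
\]
In the second case we omit the last term. Here $M\ge2$ is a large constant depending on $k$. We claim that $|D^kf|<\Theta$.

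If not, there is a first contact point $(x,t)$, with $|x|<1$ and $t>0$. Put $r:=\Theta(x,t)^{-1/(k-1)}$. For $M$ large, $r$ is much smaller than $1-|x|$, and in the first case $r^{1+s}\le t$. After rescaling by $r$ we therefore have $\lambda=1$, $\|\Theta\|_{C^2(B_1(x))}\le C$ and $|\partial_t\Theta|\le C$ at $(x,t)$. By interpolation, all the derivatives of $f$ of order $1,\dots,k$ are bounded on $B_1(x)$. Lemma \ref{TOP}, with $\Phi=F(\cdot,f)$, gives
\[
-C\le\partial_t\Theta\le\partial_t|U|\le-c\,\Gamma+C,
\]
with constants independent of $\theta_k$.

Now let $\zeta$ be a standard mollifier supported in $B_{r_0}$. Integrating by parts $k-1$ times,
\[
\Big|\int\zeta(h)U(x+h)\,dh\Big|\le C\theta_kr_0^{1-k}.
\]
The right side equals $\frac12$ for $r_0=(2C\theta_k)^{1/(k-1)}$. Since $|U(x)|=1$, we get $\int\zeta|\Delta_hU|^2\ge\frac14$, and so $\Gamma\ge c\,r_0^{-1-s}$. This is a contradiction if $\theta_k$ is small.
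\end{proof}

\begin{rmk}\label{higher}{\rm
Near a regular point, the solution is bounded in $C^k$ for every $k$. Indeed, by the $C^3$ bound and Lemma \ref{balls}, the normal oscillates arbitrarily little in sufficiently small space-time cylinders. So Lemma \ref{SMOOTH} applies there.}
\end{rmk}

\section{The profile of the neckpinch}

\begin{proof}[Proof of Theorem \ref{thm-profile}]
After scaling and a shift in time, $E_t$ is a $\theta_0$-neck in $\Cy_2$ for $t\in[0,T)$. We use Proposition \ref{KEY} with $p=2$, $k=4$, $A=2$ and $N=N_0$. We shall fix first a small $\epsilon'\le\epsilon$, and then a small $\theta_0\le\min\{\bar\theta,\theta_5\}$.

Choose $t_1\in(0,T)$, and put $\delta(x):=\delta_0(1-|x|^2)$ on $B_1$. We take $\delta_0\le\frac1{10}$ so small that $\delta_0^{1+s}\le t_1$ and $W\ge\delta$ on $B_1\times[0,t_1]$. Let $\phi:=\delta^{(1-s)/2}$. Then
\[
\sigma=(W/\delta)^{\frac{1-s}2},\qquad\ell=\delta\,\sigma^{\frac{1+s}{1-s}},\qquad v\ell^{-2}=\delta^{s-1}.
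\]
Let $\Omega:=\{(x,t)\in B_1\times[0,T):W<\delta\}$. Note that $t>t_1$ on $\Omega$.

\smallskip
\emph{Step 1: estimates at the scale of the width.} Let $(x,t)\in\Omega$ and $\rho:=cW(x,t)$, with $c$ small. Apply Lemma \ref{balls} to balls lying above and below the neck. It shows that
\[
W(y,t')\ge W(y,t)-C\rho\ge\tfrac12W(x,t)\qquad\text{for }y\in B_\rho(x),\ t'\in[t-\rho^{1+s},t].
\]
So Lemma \ref{SMOOTH}, with $k=5$, applies to each sheet. Interpolating with the slope bound, we find on $\Omega$
\begin{equation}\label{rough}
|D^ja|+|D^jb|\le C\theta_0^{1/4}W^{1-j}\quad(j=2,3,4),\qquad|D^2v|\le C\theta_0^{1/4}W^{s-1}.
\end{equation}

\smallskip
\emph{Step 2: estimates at the scale $\ell$.} We claim that on $\Omega$
\begin{equation}\label{boot}
|D^2v|<v\ell^{-2},\qquad|D^2m|<W\ell^{-2},\qquad|D^4a|,|D^4b|<NW\ell^{-4}.
\end{equation}
We have $W\ell^{-j}=\sigma^jW^{1-j}$ and $v\ell^{-2}=\sigma^2W^{s-1}$. So, if $\theta_0$ is small in terms of $\epsilon'$, then \eqref{rough} gives \eqref{boot} with an extra factor $\frac12$ wherever $\sigma\ge\epsilon'$. For each $T'<T$, the set $\{\sigma\le\epsilon',\ t\le T'\}$ is a compact subset of $\Omega$. Hence, if the claim fails, there is a first time $t^*$ at which equality occurs, at a point $x^*$ where $\sigma<\epsilon'$.

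We check that Proposition \ref{KEY} applies at every $(x,t)$ with $t\le t^*$ and $\sigma\le\epsilon'$. We have $\ell(x)\le\epsilon'\delta(x)$. On $B_{\delta(x)/2}(x)$ the function $\delta$ varies by at most a tenth of its value, and $W<\delta$ by the slope bound. So the weak form of \eqref{boot} holds on this ball.

Let $y\in B_{\ell(x)}(x)$. Then $W(y)\le\ell(x)$, and so $\ell(y)\le C\sqrt{\epsilon'}\,\delta(x)$. For $|h|=\ell(y)$, Taylor's formula gives
\[
0\le v(y+h)\le v(y)+\nabla v(y)\cdot h+\delta(y)^{s-1}|h|^2=2v(y)+\nabla v(y)\cdot h.
\]
Hence $|\nabla v|\le2v/\ell$ at $y$. The bounds for $\phi$ in \eqref{L} hold because $|D^j\phi|\le C\phi\,\delta^{-j}$. So all the hypotheses are satisfied.

In particular, $\sigma$ decreases in time wherever $\sigma\le\epsilon'$. So there is $t'<t^*$ such that $\sigma(x^*,t')=\epsilon'$ and $\sigma(x^*,\cdot)\le\epsilon'$ on $[t',t^*]$. At $(x^*,t')$ the bounds \eqref{boot} hold with the factor $\frac12$. By Corollary \ref{ODE}, at $(x^*,t^*)$ we have
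\[
|D^2v|\le\big(\tfrac12+C\epsilon'^s\big)\delta^{s-1}<v\ell^{-2},\qquad|D^2m|\le\tfrac12W\ell^{-2}.
\]
Equality in the last bound of \eqref{boot} is excluded by Proposition \ref{KEY}(iii). The claim is proved.

\smallskip
\emph{Step 3: conclusion.} Since $W(0,t)\to0$, at some time we have $\sigma<\epsilon'$ near $x=0$, and this remains true afterwards. So Proposition \ref{KEY} applies in a fixed neighbourhood of $(0,T)$. There $\ell$ is comparable to $v^{1/2}$, and $v\ge c_*(T-t)/2$. Put $\alpha:=\frac{s(1-s)}{2(1+s)}$, so that $\sigma^s\le Cv^\alpha$. In this neighbourhood
\begin{equation}\label{final}
|\nabla v|\le Cv^{1/2},\qquad|D^2v|\le C,\qquad|D^ja|+|D^jb|\le CWv^{-j/2}\quad(2\le j\le4),
\end{equation}
and
\begin{equation}\label{rates}
|\partial_tD^2v|\le C(T-t)^{\alpha-1},\qquad|\partial_tD^jm|\le C(T-t)^{-\frac{s+j}2}\quad(j=0,1).
\end{equation}
The right sides in \eqref{rates} are integrable, and $\partial_tv$ is bounded. Hence $v$ converges in $C^2$ and $m$ converges in $C^1$ as $t\to T$.

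By \eqref{final}, $|D^3v|\le C(T-t)^{-1/2}$. Given nearby points $x,y$, put $\tau:=\max\{T-t,|x-y|\}$ and compare with the time $T-\tau$. We get
\[
|D^2v(x,t)-D^2v(y,t)|\le C|x-y|\tau^{-1/2}+C|x-y|^\alpha\le C|x-y|^\alpha.
\]

By \eqref{final} again, $\nabla W\to0$ as $(x,t)\to(0,T)$. So both sheets have the limit slope $\nabla m(0,T)$. We rotate to make this slope zero. The hypotheses of the theorem still hold in a smaller cylinder, and so does everything proved above.

Now $\partial_tv\to-c_*$ as $(x,t)\to(0,T)$. Also, $v(\cdot,T)$ is a nonnegative $C^2$ function which vanishes at $0$. This gives \eqref{profile}, with $Q(x):=\frac12D^2v(0,T)x\cdot x$. By \eqref{rates}, $m(0,t)=O((T-t)^{1-s/2})$, which is $o((T-t)^{1/(1+s)})$. This completes the proof of (i). Statement (ii) follows from Proposition \ref{KEY}(ii), and from \eqref{final} with $j=2$.

Finally, by \eqref{final}, the singular points near the origin have the form $(x,m(x,T))$ with $v(x,T)=0$. At such points $\nabla v(x,T)=0$. The last statement follows from the implicit function theorem, applied to the components of $\nabla v(\cdot,T)$ orthogonal to $\ker Q$.
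\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-after}]
Let $(x_j,z_j,t_j)\to(0,0,T)$ be a sequence of points different from the limit, and write $\rho_j^{1+s}$ for the value of $\varrho$ at the $j$-th point. Suppose that $\Psi/\varrho\to\psi\ne0$ along the sequence. It suffices to show that, along a subsequence, $u$ has the sign of $\psi$.

We rescale by $\rho_j$ around the point $(x_j,m(x_j,T))$, and we take $t_j':=T-2\rho_j^{1+s}$ as the new initial time. By \eqref{rates},
\[
|m(x_j,T)-m(x_j,t_j')|\le C\rho_j^{(1+s)(1-s/2)}=o(\rho_j).
\]
The slopes of both sheets tend to zero at $(0,T)$. So by \eqref{profile}, along a subsequence, the rescaled necks at time $t_j'$ converge locally uniformly to the slab $\{|z|<\widehat W/2\}$, where
\[
\widehat W^{1+s}=2c_*+\lim_j\rho_j^{-1-s}Q(x_j).
\]

Let $d_j$ be the signed distance from the boundary of the rescaled set, positive in the phase forming the neck. Let $u_j$ be the level set solution with datum $\arctan d_j$. By (S1) and the geometric invariance of the flow, $u_j$ has the same sign as the rescaled $u$.

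The $u_j$ are uniformly Lipschitz in space, and they are equicontinuous in time by comparison with balls. By stability and uniqueness they converge locally uniformly to the solution whose level sets are shrinking slabs, namely
\[
\widehat u(x,z,t)=\arctan\Big(\tfrac12\widehat W-\tfrac12\big(|2z|^{1+s}+c_*t\big)^{\frac1{1+s}}\Big).
\]
Along a further subsequence, the rescaled points converge to some $(0,\hat z,\hat t)$ with $\hat t\in[1,3]$. By construction $\widehat W^{1+s}-|2\hat z|^{1+s}-c_*\hat t=\psi$. So $\widehat u$ has the sign of $\psi$ at this point, and the conclusion follows.
\end{proof}

\section{Stability and neckpinches of higher order}

Throughout this section $\phi\equiv1$, so $\ell=v^{1/p}$. Given $p$, we put $k=p+2$ and
\[
\theta:=\tfrac1{10}\min\{\theta_0,\bar\theta,\theta_{k+1}\}.
\]
We first show that, for a sufficiently thin neck, only \eqref{L} has to be checked.

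\begin{prop}\label{TRAP}
Given $p$, $A$ and $N\ge N_0$, there is $\epsilon_1\in(0,\epsilon)$ with the following property. Let $\mathcal E$ be a family of smooth bounded sets which is bounded in $C^{k+1}$ outside $\Cy_{R/8}$. Assume that each of them is a $\theta/4$-neck in $\Cy_{2R}$, and satisfies on $B_{2R}$
\[
|a|,|b|\le R/4,\qquad\sigma\le\epsilon_1,\qquad\ell\le AR,
\]
as well as \eqref{L} and \eqref{U} with constants $A/2$ and $N/2$.

Let $E_t$, $t\in[0,T)$, be the maximal smooth solution starting from $E_0\in\mathcal E$, and let $v(0,0)$ be small enough. Then, until \eqref{L} is violated in $B_{R/2}$:
\begin{itemize}
\item[(a)] $t\le2v(0,0)/c_*$, the set $E_t$ is a $\theta$-neck in $\Cy_R$, and the hypotheses of Proposition \ref{KEY} hold at every $x\in\overline{B}_{R/2}$;
\item[(b)] outside $\Cy_{R/2}$, the $C^k$ distance between $\partial E_t$ and $\partial E_0$ tends to $0$ with $v(0,0)$, uniformly over $\mathcal E$.
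\end{itemize}
If \eqref{L} is never violated, then $v(\cdot,T)$ has a zero in $B_{R/2}$. The singular points at time $T$ correspond exactly to the zeros of $v(\cdot,T)$, and they are flat neckpinches.
\end{prop}

\begin{proof}
We write $o(1)$ for quantities which tend to zero with $v(0,0)$. Consider the largest time interval on which, in addition to \eqref{L} on $B_{R/2}$, the following hold:
\begin{itemize}
\item[(1)] $E_t$ is a $\theta$-neck in $\Cy_R$ satisfying \eqref{L} and \eqref{U} on $B_R$, with $\sigma\le\epsilon$ and $\ell\le AR$ on $B_{R/2}$;
\item[(2)] at every $X\in\partial E_t\setminus\Cy_{R/4}$, the normal differs by at most $2\theta$ from the normal of $\partial E_0$ at the point nearest to $X$.
\end{itemize}
We show that these conditions cannot be the first to fail.

On this interval Proposition \ref{KEY} applies on $\overline B_{R/2}$. So $v$, $\ell$ and $\sigma$ decrease there, and $t\le2v(0,0)/c_*=o(1)$. By Lemma \ref{balls}, points farther than $o(1)$ from $\partial E_0$ keep their phase.

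Let $X_0\in\partial E_0\setminus\Cy_{R/3}$. By (2), in a small fixed neighbourhood of $X_0$, each line parallel to the initial normal at $X_0$ crosses $\partial E_t$ only in the outward direction. It therefore crosses exactly once. So $\partial E_t$ is there a single graph, with slope at most $\theta_{k+1}$. The second case of Lemma \ref{SMOOTH} bounds it in $C^{k+1}$. By interpolation, it is $o(1)$-close to $\partial E_0$ in $C^k$.

This proves (b). It also makes (2) strict outside $\Cy_{R/2}$. Since the initial width is bounded below outside $B_{R/8}$, it makes (1) strict on $B_R\setminus B_{R/2}$ as well.

On $\overline B_{R/2}$, the bound \eqref{U} stays strict by Proposition \ref{KEY}(iii). Moreover $|\nabla W|\le A\sigma\le A\epsilon_1$, and $\nabla m$ changes by at most $C\epsilon_1^{1+s}$, by Corollary \ref{ODE}. For $\epsilon_1$ small, the slopes therefore remain below $\theta/2$. So (1) and (2) are strict in $\Cy_{R/2}$ too, and (a) follows.

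Suppose finally that \eqref{L} is never violated. The functions $W(\cdot,t)$ are uniformly Lipschitz and decrease on $\overline B_{R/2}$, so they converge uniformly as $t\to T$. By (b) and Proposition \ref{KEY}(i), all points are regular except those corresponding to zeros of $v(\cdot,T)$. There is at least one zero, since otherwise the solution would continue past $T$. At a zero, $m$ converges as $t\to T$, because $|\partial_tm|\le Cv^{-s/p}\le C(T-t)^{-s/p}$. So each zero gives a flat neckpinch.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-orders}]
Let $\psi(x)$ be a smooth radial function which equals $1$ on $B_{1/2}$, is positive on $B_1$ and negative outside $\overline B_1$, and has nonzero gradient on $\partial B_1$. Let the index $i$ range over $\{2,4,\dots,p-2\}$, which is empty if $p=2$. For small $\eta,\varepsilon>0$ and for $\xi=(\xi_i)$ with $|\xi|\le\eta$, set
\[
v_0:=\varepsilon+\sum_i\xi_i\,\varepsilon^{1-i/p}|x|^i+|x|^p,\qquad E_0:=\big\{4z^2<\psi\,v_0^{2/(1+s)}\big\}.
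\]
Then $\partial E_0$ is a smooth embedded sphere. By uniqueness, its evolution is radial in $x$ and even in $z$, so $m\equiv0$. Put $y(t):=v(0,t)$, and define $\xi(t)$ by the Taylor expansion
\[
v(x,t)=y(t)+\sum_i\xi_i(t)\,y(t)^{1-i/p}|x|^i+O(|x|^p).
\]

For a small $R$, to be chosen, we consider the conditions
\begin{equation}\label{cond}
|\xi(t)|\le\eta,\qquad|D^p(v-|x|^p)|\le\eta\quad\text{on }B_{R/2}.
\end{equation}
By Taylor's formula they imply
\[
|D^j(v-y-|x|^p)|\le C\eta\,(y+|x|^p)^{1-j/p}\qquad(0\le j\le2).
\]
We fix $\eta$ so small that this makes $v$ comparable to $y+|x|^p$. Then \eqref{cond} implies \eqref{L} on $B_{R/2}$ with a constant $A/2$ which depends only on $p$. We may choose $A$, and then $N\ge N_0$, so that initially \eqref{L} and \eqref{U} hold on $B_{1/2}$ with constants $A/2$ and $N/2$.

We now take $R$ small, and then $\varepsilon$ small. Initially, $\sigma$ and the slopes are at most $CR^{p/(1+s)-1}$ on $B_{2R}$, and $p>1+s$. So, enlarging $A$ beforehand if necessary, Proposition \ref{TRAP} applies for as long as \eqref{cond} holds.

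By Corollary \ref{ODE}, $D^pv$ changes by at most $C\sup\sigma^s$, which is less than $\eta/2$ for $R$ small. So the second condition in \eqref{cond} cannot fail first. Proposition \ref{KEY}(ii) at $x=0$ gives
\[
\dot y=-c_*+O(\sigma^s),\qquad\frac d{dt}\big(\xi_iy^{1-i/p}\big)=O\big(\sigma^sy^{-i/p}\big),
\]
and therefore
\begin{equation}\label{modes}
y\,\dot\xi_i=\Big(1-\frac ip\Big)c_*\xi_i+O(\sigma^s).
\end{equation}
For $R$ small, $\xi(t)$ thus crosses the sphere $|\xi|=\eta$ transversally outwards whenever it reaches it.

Suppose that $p\ge4$, and that every initial $\xi$ leads to an exit before the singular time. By (S3) and transversality, the exit point depends continuously on $\xi$. It equals $\xi$ when $|\xi|=\eta$. This would be a retraction of a closed ball onto its boundary, which is impossible. Hence, for some $\xi$, conditions \eqref{cond} hold up to the singular time $T$. For $p=2$ no choice is needed.

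For this solution $v$ is comparable to $y+|x|^p$. So, by Proposition \ref{TRAP}, the origin is the only singular point, and it is a flat neckpinch. In particular $y=c_*(T-t)(1+o(1))$.

We have $\int^Tdt/y=\infty$, and $\sigma(0,t)$ decreases to zero. Hence a bounded solution of \eqref{modes} must tend to zero. By Corollary \ref{ODE}, $D^pv$ is continuous at $(0,T)$. By radial symmetry and \eqref{cond}, its limit is $\kappa D^p|x|^p$ with $\kappa>0$. Taylor's formula gives the stated expansion.

Finally, Proposition \ref{KEY}(i) gives $|D^ja|\le Cv^{\frac1{1+s}-\frac jp}$, which is bounded for $2\le j\le p/(1+s)$. Outside the neck we use Proposition \ref{TRAP}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
The class is nonempty by Theorem \ref{thm-orders} with $p=2$. Let $\bar E_0$ belong to it. Suppose that its neckpinch occurs at $(0,\bar T)$, in coordinates in which $\nabla\bar m(0,\bar T)=0$. We take $p=2$.

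By \eqref{final} and nondegeneracy, there is $A_0\ge1$ such that, near $(0,\bar T)$, the solution $\bar E_t$ satisfies \eqref{L} with constant $A_0$, and
\[
D^2\bar v\ge2A_0^{-1}\,{\rm Id},\qquad|D^2\bar v|\le A_0/2.
\]
Put $A:=4A_0$, and choose $N\ge N_0$ such that \eqref{U} holds there with constant $N/4$.

As $R\to0$ and $t\to\bar T$, the slopes and $\sigma$ tend to zero on $B_{2R}$. Also $\bar v(x,\bar T)\le A_0|x|^2/4$. Hence, for $R$ small and $t$ close to $\bar T$, the sets $\bar E_t$ satisfy the hypotheses of Proposition \ref{TRAP} with room to spare. The bound outside $\Cy_{R/8}$ comes from Remark \ref{higher}, since there is no other singular point.

Let $E_0^j\to\bar E_0$ smoothly. By (S3), we can let $t_j\to\bar T$ so slowly that the following hold. The sets $E^j_{t_j}$ exist and form a family as in Proposition \ref{TRAP}. Moreover, $v^j(\cdot,t_j)\to\bar v(\cdot,\bar T)$ in $C^2(B_R)$ and $m^j(\cdot,t_j)\to\bar m(\cdot,\bar T)$ uniformly. We restart the flow at time $t_j$ and drop the index $j$.

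Until \eqref{L} is violated, Corollary \ref{ODE} shows that $D^2v$ changes on $B_{R/2}$ by at most $C\sup\sigma^s\le CR^{2\alpha}$. We may assume that $R$ was chosen to make this less than $1/(4A_0)$. Together with Proposition \ref{TRAP}(b), this gives, for $j$ large,
\begin{equation}\label{convex}
D^2v\ge A_0^{-1}\,{\rm Id},\qquad|D^2v|\le A_0\qquad\text{on }B_R.
\end{equation}
On $\overline B_{R/2}$ we have $v\le A_0R^2/4$. So we may use $v(x+h)\ge0$ with $|h|=(v(x)/A_0)^{1/2}\le R/2$, and Taylor's formula gives
\[
|\nabla v|\le\tfrac32(A_0v)^{1/2}\le\tfrac A2\,v/\ell.
\]
The bound $|D^2m|\le\frac A2W\ell^{-2}$ is preserved, by Corollary \ref{ODE}. Thus \eqref{L} holds with constant $A/2$, and it is never violated.

By Proposition \ref{TRAP} and \eqref{convex}, at the singular time $T_j$ the function $v(\cdot,T_j)$ has exactly one zero $x_j$. It corresponds to the only singular point $X_j$, which is a flat neckpinch. Moreover, $v(x,T_j)\ge|x-x_j|^2/(2A_0)$. This means that a point $X$ of one limit sheet is at distance at least $c|X-X_j|^{2/(1+s)}$ from the other sheet. This property does not depend on the coordinates, so the neckpinch is nondegenerate.

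Lastly, $T_j-t_j\to0$ by Proposition \ref{TRAP}(a), so $T_j\to\bar T$. By the bounds on $\partial_tv$ and $\partial_tm$, the functions $v(\cdot,T_j)$ and $m(\cdot,T_j)$ converge uniformly on $B_{R/2}$ to $\bar v(\cdot,\bar T)$ and $\bar m(\cdot,\bar T)$. Hence $X_j\to0$.
\end{proof}

\end{document}
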